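\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\usepackage{chngcntr}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\shO}{\mathscr{O}}
\newcommand{\Dmod}{\mathscr{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\derR}{\mathbf{R}}
\newcommand{\RG}[1]{\derR\underline{\Gamma}_{#1}}
\newcommand{\pD}{{}^{p}\mathbf{D}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\DB}{\underline{\Omega}}
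\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\lcd}{lcd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}

\begin{document}

\title[Local cohomological dimension and multiplicity]{Local cohomological
dimension, multiplicity, and the Barth--Larsen theorem for singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subvariety of codimension $c$ in a smooth variety has local
cohomological dimension at most $c+(c-1)m$, where $m$ is the number of values
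taken by its multiplicity at the points where it is not a local complete
intersection. We prove the same bound for perverse sheaves and for each step of
the Hodge filtration on local cohomology, and deduce a Barth--Larsen theorem
for projective varieties with arbitrary singularities. These bounds are sharp
for all $c$ and $m$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Z$ be a proper closed subset of a smooth, irreducible, $n$-dimensional
variety $X$, and assume that all of its irreducible components have codimension
at most $c$. This paper is concerned with the local cohomological dimension
$$\lcd(X,Z)=\max\{q\mid \cH^q_Z(\shO_X)\neq 0\}.$$
Over $\CC$, this invariant has been characterized topologically by Ogus
\cite{Ogus} (see also \cite{RSW}), and in terms of log resolutions by
Musta\c{t}\u{a} and Popa \cite{MP}. It governs Lefschetz theorems, local
vanishing, and the depth of the Du Bois complexes of $Z$; see \cite{Ogus},
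\cite{MP}, \cite{PP}, \cite{Burke}. In order to apply these results, one needs to
bound it by quantities that can be read off the geometry of $Z$.

The classical bounds lie far apart. If $Z$ is a local complete intersection,
then $\lcd(X,Z)\le c$, and if this holds away from finitely many points, then
$\lcd(X,Z)\le 2c-1$. For arbitrary $Z$, Faltings \cite{Faltings} proved that
\begin{equation*}
\lcd(X,Z)\le \left(1-\tfrac1c\right)n+1.\tag{$*$}
\end{equation*}
This is optimal by \cite{Lyubeznik1}. It has been refined and extended in
\cite{HL}, \cite{Lyubeznik2}, \cite{DT}, \cite{Batavia}, but the resulting bounds
still grow linearly with $n$. In positive characteristic one also has
$\lcd(X,Z)\le n-\depth(\shO_Z)$ by \cite{PS}. In characteristic zero this holds
when the depth is at most $3$, and fails in general; see \cite{Varbaro},
\cite{DT}.

We show here that the passage from one extreme to the other is controlled by the
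multiplicity of $Z$. The bounds we obtain do not involve $n$, the number of
equations of $Z$, or the dimension of its singular locus.

\medskip
\noindent
{\bf Local cohomological dimension and multiplicity.}
We give $Z$ and its irreducible components $Z_1,\dots,Z_r$ the reduced
structure. For a point $x\in Z$, not necessarily closed, we put
$$e_Z(x)=\sum_{i=1}^r\mult_x(Z_i),$$
where $\mult_x(Z_i)=0$ if $x\notin Z_i$. When $Z$ has pure dimension, this is the
Hilbert--Samuel multiplicity of $\shO_{Z,x}$. Given a closed subset
$S\subseteq Z$, we denote by $m(Z,S)$ the largest $m$ for which there are points
$x_1,\dots,x_m\in S$ with
$$x_{i+1}\in\overline{\{x_i\}}\quad\text{and}\quad
e_Z(x_1)<e_Z(x_2)<\cdots<e_Z(x_m),$$
with $m(Z,\emptyset)=0$. In particular, $m(Z,S)$ is at most the number of values
of $e_Z$ on $S$. When $S$ is the set of points at which $Z$ is not a local
complete intersection, we simply write $m(Z)$.

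\begin{intro-theorem}\label{thm:lcd}
Let $X$ be a smooth, irreducible variety over an infinite field of any
characteristic. If $Z\subsetneq X$ is a closed subset whose irreducible
components have codimension at most $c$, then
$$\lcd(X,Z)\le c+(c-1)\,m(Z).$$
In particular, if $e_Z\le e$ everywhere on $Z$, then $\lcd(X,Z)\le (c-1)e+1$.
\end{intro-theorem}

For instance, if $Z$ has at worst double points, then it satisfies the same bound
$2c-1$ as an isolated singularity. Equality holds in the theorem for transversal
unions of linear subspaces and, in characteristic zero, for the varieties defined
by the maximal minors of a generic matrix or by the submaximal Pfaffians of a
generic skew-symmetric matrix of odd size; see \S\ref{scn:examples}. Thus over
$\CC$ the bound cannot be improved even for irreducible varieties with rational
singularities.

Theorem \ref{thm:lcd} follows from a more precise local statement. We write
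$\lcd_x(X,Z)$ for the largest $q$ such that $\cH^q_Z(\shO_X)_x\neq0$.

\begin{intro-theorem}\label{thm:chain}
In the setting of Theorem \ref{thm:lcd}, let $x\in Z$ be such that
$\lcd_x(X,Z)>c$. Then there is a point $y\in Z$ specializing to $x$ such that
$$e_Z(y)<e_Z(x)\quad\text{and}\quad
\lcd_x(X,Z)-\lcd_y(X,Z)\le\min\{c,\delta\}-1,$$
where $\delta=\dim\shO_{X,x}-\dim\shO_{X,y}$.
\end{intro-theorem}

Without the first inequality, this is a form of the inductive criterion of
Faltings, and it implies $(*)$; see Corollary \ref{cor:Faltings}. The new
assertion is that each step of the induction forces the multiplicity to drop.
Both theorems hold, with the same proofs, on every integral, excellent, regular
scheme of finite dimension over an infinite field.

\medskip
\noindent
{\bf The Barth--Larsen theorem.}
From now on the ground field is $\CC$. Local cohomology sees only the rational
topology of $Z$, but the bound above remains true for torsion.

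\begin{intro-theorem}\label{thm:perverse}
Let $Z\subsetneq X$ be as above, and put $q=c+(c-1)\,m(Z)$. For every field
$\Lambda$ and every perverse sheaf $K$ of $\Lambda$-vector spaces on $X$, we have
$$\RG{Z}K\in\pD^{\le q}.$$
In particular, the link of $Z$ at any closed point has trivial reduced integral
homology in degrees $\le n-q-2$.
\end{intro-theorem}

Barth \cite{Barth} and Larsen \cite{Larsen} proved that if $Y\subset\PP^N$ is
smooth of codimension $c$, then the pair $(\PP^N,Y)$ is $(N-2c+1)$-connected.
This remains true for local complete intersections; see \cite{Ogus}, \cite{FL}.
For other singularities, the known extensions depend on the number of local
equations or on the local topology of $Y$, as in \cite{GM} and \cite{HaLe}, or
else hold in a range of order $N/c$, as in \cite{Lyubeznik2}. By applying the
results above to the cone over $Y$, we obtain the following.

\begin{intro-theorem}\label{thm:Barth}
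Let $Y\subsetneq\PP^N$ be a nonempty closed subset whose irreducible components
have codimension at most $c$, and let $m=m(Y)$. Then
$$H_i(\PP^N,Y;\ZZ)=0\quad\text{for all}\quad i<N-(c-1)(m+2).$$
If $Y$ is irreducible, then $\pi_i(\PP^N,Y)=0$ in the same range. Moreover,
$H^i(\PP^N\smallsetminus Y,\mathscr{F})=0$ for every quasi-coherent sheaf
$\mathscr F$ and every $i>(c-1)(m+2)$.
\end{intro-theorem}

For $m=0$ this is the classical range, and each further value of the multiplicity
shortens it by $c-1$. In particular, if all points of $Y$ have multiplicity at
most $e$, then the theorem applies for $i<N-(c-1)(e+1)$. The range is optimal for
all $c\ge2$ and $m\ge0$; see Example \ref{ex:Stiefel}.

\medskip
\noindent
{\bf The Hodge filtration and the Du Bois complex.}
The sheaves $\cH^q_Z(\shO_X)$ carry a Hodge filtration $F_\bullet$, studied in
\cite{MP} and more recently in \cite{CDO}. Theorem \ref{thm:lcd} holds separately
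for each step of this filtration, and for a given step one only needs to count
multiplicities along the locus where that step causes trouble.

\begin{intro-theorem}\label{thm:Hodge}
Let $Z\subsetneq X$ be as above, and let $k\ge0$. Suppose that $S\subseteq Z$ is
a closed subset outside of which $F_k\cH^q_Z(\shO_X)=0$ for all $q>c$. Then
$$F_k\cH^q_Z(\shO_X)=0\quad\text{for all}\quad q>c+(c-1)\,m(Z,S).$$
\end{intro-theorem}

For every $k$, the hypothesis holds if $Z\smallsetminus S$ is a local complete
intersection. For $k=0$, it is enough that $Z\smallsetminus S$ be
Cohen--Macaulay, by \cite[Theorem C]{MP}. In terms of the graded pieces $\DB^p_Z$
of the Du Bois complex, we deduce:

\begin{intro-corollary}\label{cor:depth}
Under the hypotheses of Theorem \ref{thm:Hodge}, we have
$$\depth(\DB^p_Z)\ge n-c-p-(c-1)\,m(Z,S)\quad\text{for}\quad 0\le p\le k.$$
\end{intro-corollary}

Applications to local vanishing, and to $h$-differentials on varieties with
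non-isolated singularities, are given in \S\ref{scn:DB}.

All the proofs rest on one construction. We choose a component $W$ of $Z$ and a
general local projection $X\to B$ that is finite on $W$, and pass to the finite
cover $X\times_BW$ of $X$. The preimage of $Z$ then contains the diagonal copy of
$W$, which is cut out by $c$ equations however singular $W$ may be. Arguments
involving a diagonal have a long history in this subject; see \cite{Faltings},
\cite{HL}, \cite{FL}, and, in connection with ramification, \cite{GL}. The point
here is that over the locus where $W$ is equimultiple, the cover has no points
\emph{other} than those of the diagonal. This follows from Zariski's description
of multiplicity as a ramification index, and it makes possible an induction on
the multiplicity in place of the usual induction on the dimension.

\medskip
\noindent
{\bf Notation.}
Throughout the paper $X$, $Z$, $n$, and $c\ge1$ are as in the first paragraph.
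The ground field is $\CC$, except in \S\ref{scn:mult} and in Section
\ref{ch:lcd}.
\begin{enumerate}
\item $e(R)$ is the multiplicity of a local ring $R$, and $e(\fa;R)$ is that of
an ideal $\fa$ primary to the maximal ideal. The zero ring has multiplicity $0$.
\item $\cd(R,I)$ is the largest $q$ such that $H^q_I(R)\ne0$.
\item $\RG{T}$ is the derived functor of the subsheaf of sections supported on a
closed subset $T$.
\item $(\pD^{\le0},\pD^{\ge0})$ is the middle perverse $t$-structure on bounded
constructible complexes.
\end{enumerate}

\section{Multiplicity and finite projections}

\subsection{Multiplicity and ramification}\label{scn:mult}
We use the following standard facts; see \cite[\S14]{Matsumura} and
\cite{Villamayor}. The multiplicity is upper semicontinuous on an integral
excellent scheme, and it equals $1$ exactly at the regular points. It is
preserved by flat local homomorphisms with regular closed fiber. Finally, if $R$
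is a local ring of dimension $d$ with infinite residue field, then its maximal
ideal has a reduction $(t_1,\dots,t_d)$. The $t_i$ are then linearly independent
modulo the square of the maximal ideal, and $e\big((t_1,\dots,t_d);R\big)=e(R)$.

The next lemma is a form of Zariski's multiplicity formula; cf.\
\cite{Villamayor}.

\begin{lemma}\label{lem:Zariski}
Let $A$ be a regular domain, and let $C$ be a reduced finite $A$-algebra of
generic rank $e$, all of whose minimal primes contract to $0$. For every prime
$\fp$ of $C$ we have $e(C_\fp)\le e$. If equality holds, then
$\Spec\big(k(\fp)\otimes_AC\big)$ consists of one point.
\end{lemma}

\begin{proof}
After localizing, we may assume that $A$ is local with maximal ideal
$\fa=\fp\cap A$. By going-down, $\dim C_{\fp'}=\dim A$ for every maximal ideal
$\fp'$ of $C$. Since $A$ is regular, the multiplicity of $\fa$ on the $A$-module
$C$ is $e$. Decomposing the Artinian rings $C/\fa^tC$ into local factors, we
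obtain
\begin{equation}\label{eq:Zariski}
e=\sum_{\fp'}[k(\fp'):k(\fa)]\cdot e(\fa C_{\fp'};C_{\fp'})
\ \ge\ \sum_{\fp'}[k(\fp'):k(\fa)]\cdot e(C_{\fp'}).
\end{equation}
Every term on the right is a positive integer. Therefore $e(C_\fp)\le e$, and in
case of equality $\fp$ is the only prime over $\fa$, with $k(\fp)=k(\fa)$. This
gives the last assertion.
\end{proof}

\subsection{The multiplicity filtration and the relative diagonal}
\label{scn:diagonal}
Let $S\subseteq Z$ be closed, and put $m=m(Z,S)$. For $i\ge0$, let $S_i$ be the
set of those $x\in S$ that are the last term of a chain of specializations of
$i+1$ points of $S$ along which $e_Z$ strictly increases. Then
\begin{equation}\label{eq:filtration}
S=S_0\supseteq S_1\supseteq\cdots\supseteq S_m=\emptyset.
\end{equation}

\begin{lemma}\label{lem:filtration}
Each $S_i$ is closed. If $x\in S_i\smallsetminus S_{i+1}$, then the multiplicity
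of every irreducible component of $Z$ is constant on a neighborhood of $x$ in
$S_i$.
\end{lemma}

\begin{proof}
Suppose that $S_i$ is closed, and let $\eta$ run over its generic points. By
semicontinuity,
$$S_{i+1}=\bigcup_\eta\big\{x\in\overline{\{\eta\}}\mid e_Z(x)>e_Z(\eta)\big\},$$
and this set is closed. If $x\in S_i\smallsetminus S_{i+1}$, then
$e_Z(\eta)=e_Z(x)$ for all $\eta$ specializing to $x$. Hence $e_Z(y)\ge e_Z(x)$
for all $y\in S_i$ near $x$. On the other hand, $\mult_y(Z_j)\le\mult_x(Z_j)$ for
all $j$ and all $y$ near $x$. On $S_i$ these must therefore all be equalities.
\end{proof}

The following proposition provides the local model used in Sections
\ref{ch:top} and \ref{ch:Hodge}.

\begin{proposition}\label{prop:model}
Let $x\in S_i\smallsetminus S_{i+1}$ be a closed point. After replacing $X$ by an
\'etale neighborhood of $x$, and $Z$ and $S_i$ by their preimages, we can find a
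smooth morphism $\pi\colon X\to B$ to a smooth, irreducible variety of dimension
$d$, with $n-c\le d<n$, and a reduced closed subscheme $W\subseteq Z$ of pure
dimension $d$, such that:
\begin{enumerate}
\item[i)] The morphism $W\to B$ is finite and surjective. Hence so is the
projection
$$\rho\colon X'=X\times_BW\to X.$$
\item[ii)] The diagonal $\Delta=\{(w,w)\mid w\in W\}$ is locally defined in $X'$
by $c$ equations.
\item[iii)] As sets, we have
$\rho^{-1}(S_i)\subseteq\Delta\subseteq\rho^{-1}(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be an irreducible component of $Z$ through $x$, and put $d=\dim W$ and
$e=\mult_x(W)$. By Lemma \ref{lem:filtration}, after shrinking $X$ we have
$\mult_y(W)=e$ for all $y\in S_i$. In particular, $S_i\subseteq W$.

Choose functions $t_1,\dots,t_d$ on $X$ near $x$ that generate a reduction of the
maximal ideal of $\shO_{W,x}$. After shrinking $X$ again, they define a smooth
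morphism $X\to\AAA^d$ whose restriction to $W$ is quasi-finite at $x$. By
\cite[18.12.1]{EGA}, there is a connected \'etale neighborhood $(B,b)$ of
$0\in\AAA^d$ and a decomposition into open and closed subschemes
$$W\times_{\AAA^d}B=W'\sqcup W'',$$
where $W'$ is finite over $B$ and $(x,b)$ is its only point over $b$. We replace
$X$ by the connected component of $(x,b)$ in
$(X\times_{\AAA^d}B)\smallsetminus W''$, and $W$ by $W'$. Note that each
component of $W'$ has dimension $d$, hence surjects onto $B$ and contains
$(x,b)$. This gives i). Moreover, the equality in (\ref{eq:Zariski}), applied at
$b$, shows that $W\to B$ has degree $e$.

The diagonal is a section of the smooth morphism $X'\to W$ of relative dimension
$n-d\le c$, which gives ii). The second inclusion in iii) holds since
$W\subseteq Z$. For the first one, let $y\in S_i$. Multiplicities do not change
under \'etale morphisms, so $\mult_y(W)=e$ is the degree of $W\to B$. By Lemma
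\ref{lem:Zariski} the fiber $\rho^{-1}(y)$ has only one point, which must be the
one lying on $\Delta$.
\end{proof}

\section{Local cohomological dimension}\label{ch:lcd}

\subsection{The case of complete local rings}
If $I$ is an ideal in a Noetherian ring $R$, then $H^i_I(M)=0$ for all
$R$-modules $M$ and all $i>\cd(R,I)$; see \cite[Proposition 2.1]{Ogus}. We also
need the following well-known fact.

\begin{lemma}\label{lem:Gruson}
If $q=\cd(R,I)$, and $M$ is a finitely generated $R$-module with
$\Supp M=\Spec R$, then $H^q_I(M)\ne0$.
\end{lemma}

\begin{proof}
The functor $H^q_I$ is right exact, so $H^q_I(M)\simeq H^q_I(R)\otimes_RM$. Let
$E$ be an injective cogenerator of the category of $R$-modules. The nonzero
module $N=\Hom_R(H^q_I(R),E)$ contains $R/\fp$ for some prime $\fp$. As
$\fp\in\Supp M$, we have $\Hom_R(M,R/\fp)\ne0$, and therefore
$\Hom_R(H^q_I(M),E)\simeq\Hom_R(M,N)\ne0$.
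\end{proof}

\begin{proposition}\label{prop:complete}
Let $R$ be a complete regular local ring containing an infinite field. Let
$I\subseteq J$ be proper ideals such that $C=R/J$ is reduced and equidimensional,
of codimension $h\ge1$. If $q=\cd(R,I)>h$, then there are a prime
$\fp\supseteq I$ and an integer $j$, with $0\le j\le h-1$, such that
$$\cd(R_\fp,IR_\fp)\ge q-j,\qquad \dim R/\fp\ge j+1,\qquad e(C_\fp)<e(C).$$
\end{proposition}

\begin{proof}
\emph{Step 1.} We begin with the formal version of the construction in
Proposition \ref{prop:model}. Let $k$ be a coefficient field of $R$, and let
$d=\dim C$. We can write
$$R=k[\![t_1,\dots,t_d,z_1,\dots,z_h]\!],$$
where $t_1,\dots,t_d$ generate a reduction of the maximal ideal of $C$. Then $C$
is finite over $A=k[\![t_1,\dots,t_d]\!]$. Its minimal primes contract to $0$ for
dimension reasons, and its generic rank is $e(C)$ by (\ref{eq:Zariski}). Consider
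the local ring
$$R'=R\otimes_AC\simeq C[\![z_1,\dots,z_h]\!].$$
It is finite over $R$, and $\Spec R'\to\Spec R$ is surjective. The multiplication
map $R'\to C$ has kernel
$$K=(z_1-\bar z_1,\dots,z_h-\bar z_h),$$
where $\bar z_i$ is the image of $z_i$ in $C$. Since $I\subseteq J$, we have
$IR'\subseteq K$. We put $U=\Spec R'\smallsetminus V(K)$.

\smallskip\noindent
\emph{Step 2.} We next produce $j$ and $\fp$. As $IR'\subseteq K$, there is an
exact triangle
$$\derR\Gamma_K(R')\longrightarrow\derR\Gamma_I(R')\longrightarrow
\derR\Gamma\big(U,\derR\Gamma_I(R')^{\sim}\big)\overset{+1}\longrightarrow.$$
We have $H^q_K(R')=0$ because $q>h$, while $H^q_I(R')\ne0$ by Lemma
\ref{lem:Gruson}. The third term thus has nonzero cohomology in degree $q$. Since
$U$ is covered by $h$ affine open subsets, the hypercohomology spectral sequence
gives an integer $j$, with $0\le j\le h-1$, such that
$$H^j(U,N^\sim)\ne0,\quad\text{where}\quad N=H^{q-j}_I(R').$$
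Cohomology on $U$ commutes with filtered colimits, so the same is true for some
finitely generated $R'$-submodule of $N$. By taking a prime filtration of this
submodule, we find $\fq\in\Supp N$ such that $H^j\big(U,(R'/\fq)^\sim\big)\ne0$.
In particular $\fq\in U$, and $\dim\big(U\cap V(\fq)\big)\ge j$ by Grothendieck
vanishing. As $U$ does not contain the closed point, it follows that
$\dim R'/\fq\ge j+1$.

Let $\fp=\fq\cap R$. Then $\dim R/\fp=\dim R'/\fq\ge j+1$. Moreover, we have
$H^{q-j}_I(R')_\fp\ne0$, hence $I\subseteq\fp$ and $\cd(R_\fp,IR_\fp)\ge q-j$.

\smallskip\noindent
\emph{Step 3.} It remains to show that $e(C_\fp)<e(C)$. If this fails, then
$\fp\supseteq J$, and Lemma \ref{lem:Zariski} shows that the fiber
$\Spec\big(k(\fp)\otimes_AC\big)$ of $\Spec R'$ over $\fp$ is a single point.
However, this fiber contains $\fq\in U$, and it also meets $V(K)$, which maps
onto $V(J)$. This is a contradiction.
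\end{proof}

\subsection{Proof of the main bound}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Let $W$ be an irreducible component of $Z$ containing $x$, of codimension
$h\le c$. Let $R$ be the completion of $\shO_{X,x}$, and let $I\subseteq J$ be
the extensions to $R$ of the ideals of $Z$ and $W$. Since $\shO_{W,x}$ is an
excellent domain, its completion $C=R/J$ is reduced and equidimensional. By
faithful flatness, $\cd(R,I)=\lcd_x(X,Z)>h$. Let $\fp$ and $j$ be given by
Proposition \ref{prop:complete}, and let $y\in Z$ be the image of $\fp$.

The local homomorphism $\shO_{X,y}\to R_\fp$ is flat, and has regular fibers by
excellence. It follows that
$$\lcd_y(X,Z)=\cd(R_\fp,IR_\fp)\ge\lcd_x(X,Z)-j$$
and
$$\mult_y(W)=e(C_\fp)<e(C)=\mult_x(W).$$
By semicontinuity for the other components of $Z$, we get $e_Z(y)<e_Z(x)$.
Finally, $j\le c-1$ and $j+1\le\dim R/\fp\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lcd}]
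Let $S$ be the locus where $Z$ is not a local complete intersection. Note that
$\lcd_x(X,Z)\le c$ for $x\in Z\smallsetminus S$. Starting with any $y_0\in Z$, we
apply Theorem \ref{thm:chain} for as long as possible. Since $e_Z$ drops at each
step, we obtain a finite sequence $y_0,\dots,y_\ell$, each term specializing to
the previous one, such that
$$\lcd_{y_\ell}(X,Z)\le c\quad\text{and}\quad\lcd_{y_i}(X,Z)>c
\quad\text{for}\quad i<\ell.$$
The points $y_0,\dots,y_{\ell-1}$ lie in $S$, hence $\ell\le m(Z)$. Therefore
$$\lcd_{y_0}(X,Z)\le c+(c-1)\ell\le c+(c-1)\,m(Z).$$
For the last assertion, note that $e_Z\ge2$ on $S$, so that $m(Z)\le e-1$.
\end{proof}

Using instead the constraint involving $\delta$, we recover the bound $(*)$.

\begin{corollary}[Faltings]\label{cor:Faltings}
For every $x\in Z$, we have
$$c\cdot\lcd_x(X,Z)\le(c-1)\dim\shO_{X,x}+c.$$
\end{corollary}

\begin{proof}
If $\lcd_x(X,Z)\le c$, this follows from $\lcd_x(X,Z)\le\dim\shO_{X,x}$.
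Otherwise it follows by induction from Theorem \ref{thm:chain}, since
$c\,(\min\{c,\delta\}-1)\le(c-1)\delta$.
\end{proof}

\subsection{Examples}\label{scn:examples}
For $c=1$ the bound in Theorem \ref{thm:lcd} is attained by every hypersurface,
so we assume here that $c\ge2$.

\begin{example}[Unions of linear subspaces]\label{ex:linear}
Let $X=(\AAA^c)^t$, and let $Z$ be the set of $(v_1,\dots,v_t)$ such that $v_i=0$
for some $i$. The complement of $Z$ is $(\AAA^c\smallsetminus\{0\})^t$, hence
$\lcd(X,Z)=(c-1)t+1$ by the K\"unneth formula. The multiplicities at the singular
points of $Z$ are $2,\dots,t$. Thus $m(Z)=t-1$, and both inequalities in Theorem
\ref{thm:lcd} are equalities, in every characteristic.

Over $\CC$, it is shown in \cite{MP} that for monomial ideals the Hodge
filtration on local cohomology is generated at level $0$. Therefore
$F_0\cH_Z^{(c-1)t+1}(\shO_X)\ne0$, so that Theorem \ref{thm:Hodge} is sharp for
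every $k$.
\end{example}

\begin{example}[Maximal minors]\label{ex:minors}
Let $X$ be the space of complex $t\times(t+c-1)$ matrices, and let $Z$ be the
locus of matrices of rank $<t$. This is an irreducible variety of codimension
$c$, with rational singularities. At a matrix of rank $t-i$ it has multiplicity
$\binom{i+c-1}{c}$, and it is a local complete intersection there only for $i=1$.
Hence $m(Z)=t-1$, and Theorem \ref{thm:lcd} gives $\lcd(X,Z)\le(c-1)t+1$. This is
the exact value, by \cite{BS}.
\end{example}

\begin{example}[Pfaffians]
Let $X$ be the space of complex skew-symmetric matrices of size $2t+1$, and let
$Z$ be the locus of matrices of rank $<2t$, which has codimension $3$. The
singular locus of $Z$ consists of $t-1$ orbits of the general linear group, hence
$m(Z)\le t-1$. We obtain $\lcd(X,Z)\le2t+1$, which is the exact value by
\cite{RWW}.
\end{example}

\section{Perverse sheaves and the Barth--Larsen theorem}\label{ch:top}

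\subsection{Perverse amplitude and finite morphisms}
We fix a field $\Lambda$, and work with analytically constructible sheaves of
$\Lambda$-vector spaces in the classical topology; see \cite[Chapters VIII and
X]{KS}.

\begin{definition}
Let $T$ be a closed analytic subset of a complex analytic space $V$. We say that
$(V,T)$ has \emph{amplitude $\le q$} if for every open subset of $V$, and every
$K\in\pD^{\le0}$ on that subset, we have $\RG{T}K\in\pD^{\le q}$.
\end{definition}

This property is local on $V$.

\begin{lemma}\label{lem:equations}
Suppose that $T$ is locally defined by $r\ge1$ equations, and let $j$ be the
inclusion of its complement. Then $(V,T)$ has amplitude $\le r$. If $K$ is a
constructible complex on $V$ such that $j^*K\in\pD^{\le a}$, then
$\derR j_*j^*K\in\pD^{\le a+r-1}$.
\end{lemma}

\begin{proof}
We use the exact triangle
\begin{equation}\label{eq:triangle}
\RG{T}K\longrightarrow K\longrightarrow\derR j_*j^*K\overset{+1}\longrightarrow.
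\end{equation}
If $r=1$, then $j$ is a Stein morphism, hence $\derR j_*j^*$ is right $t$-exact
by the analytic form of Artin vanishing; see \cite[\S10.3]{KS}. This gives the
first assertion for $r=1$, and the general case follows since
$\RG{T_1\cap T_2}=\RG{T_1}\circ\RG{T_2}$. For the second assertion, we may replace
$K$ by ${}^p\tau_{\le a}K$, and then use (\ref{eq:triangle}) and the first one.
\end{proof}

The next lemma takes the place of Lemma \ref{lem:Gruson}. Note that the degree of
$\rho$ need not be invertible in $\Lambda$.

\begin{lemma}\label{lem:finite}
Let $\rho\colon V'\to V$ be a finite morphism, and let $T'=\rho^{-1}(T)$.
\begin{enumerate}
\item[i)] If $(V,T)$ has amplitude $\le q$, then so does $(V',T')$.
\item[ii)] If $\rho$ is surjective, then the converse holds as well.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\rho_*$ is $t$-exact and conservative, and
$\rho_*\RG{T'}\simeq\RG{T}\rho_*$. Every point of $V'$ has arbitrarily small
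neighborhoods that are finite over open subsets of $V$, so i) follows.

For ii) we may work locally, so that by Lemma \ref{lem:equations} the pair
$(V,T)$ has amplitude $\le Q$ for some $Q$. It suffices to show that if $Q>q$,
then it has amplitude $\le Q-1$. Every object of $\pD^{\le0}$ is a successive
extension of objects $\mathcal F[s]$, where $\mathcal F$ is a constructible sheaf
with $\dim\Supp\mathcal F\le s$. We thus need to show that
$\RG{T}\mathcal F[s]\in\pD^{\le Q-1}$ for such $\mathcal F$.

The constructible sheaf $\mathcal E=\rho_*\Lambda_{V'}$ has nonzero stalks, since
$\rho$ is surjective. Locally on $V$ there is a finite stratification along which
both $\mathcal E$ and $\mathcal F$ are locally constant. By filtering
$\mathcal F$, we may therefore assume that $\mathcal F=u_!\mathcal L$, where $u$
is the inclusion of a stratum of dimension $\le s$ and $\mathcal L$ is a local
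system. Let $\mathcal G=u_!\big(\mathcal L\otimes(u^*\mathcal E)^\vee\big)$. By
the projection formula $\rho_*\rho^*\mathcal G\simeq\mathcal G\otimes\mathcal E$,
so evaluation gives an exact sequence
$$0\longrightarrow\mathcal F'\longrightarrow\rho_*\rho^*\mathcal G
\longrightarrow\mathcal F\longrightarrow0$$
of constructible sheaves with support of dimension $\le s$. In the resulting
triangle
$$\rho_*\RG{T'}\rho^*\mathcal G[s]\longrightarrow\RG{T}\mathcal F[s]
\longrightarrow\RG{T}\mathcal F'[s+1]\overset{+1}\longrightarrow,$$
the first term lies in $\pD^{\le q}$ by hypothesis, and the third one lies in
$\pD^{\le Q-1}$. Hence the middle term lies in $\pD^{\le Q-1}$.
\end{proof}

\subsection{The local theorem}

\begin{proof}[Proof of Theorem \ref{thm:perverse}]
Consider the filtration (\ref{eq:filtration}) of the locus $S$ where $Z$ is not a
local complete intersection. We show by induction on $i$ that
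$(X\smallsetminus S_i,Z\smallsetminus S_i)$ has amplitude $\le q_i:=c+(c-1)i$.
For $i=0$ this follows from Lemma \ref{lem:equations}, and the case $i=m(Z)$
gives the first assertion in the theorem.

For the induction step, it is enough to work near a closed point of
$S_i\smallsetminus S_{i+1}$. \'Etale morphisms are local isomorphisms in the
classical topology, so we may assume that we are in the setting of Proposition
\ref{prop:model}. Put $Z'=\rho^{-1}(Z)$, and let
$j\colon X'\smallsetminus\Delta\hookrightarrow X'$ be the inclusion. Let
$K\in\pD^{\le0}$ be defined on an open subset of $X'$. Since $\Delta\subseteq Z'$,
we have an exact triangle
$$\RG{\Delta}K\longrightarrow\RG{Z'}K\longrightarrow\derR j_*j^*\RG{Z'}K
\overset{+1}\longrightarrow.$$
The first term lies in $\pD^{\le c}$ by Lemma \ref{lem:equations}. Since
$X'\smallsetminus\Delta$ maps to $X\smallsetminus S_i$, the inductive hypothesis
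and Lemma \ref{lem:finite}i) give $j^*\RG{Z'}K\in\pD^{\le q_i}$. By Lemma
\ref{lem:equations} again, the third term lies in $\pD^{\le q_i+c-1}$. Thus
$(X',Z')$ has amplitude $\le q_{i+1}$, and by Lemma \ref{lem:finite}ii) the same
holds for $(X,Z)$.

Taking $K=\Lambda_X[n]$ and applying Verdier duality, we get
$\Lambda_Z\in\pD^{\ge n-q}$. Hence $H^i_{\{x\}}(Z,\Lambda)=0$ for $i<n-q$ and
every closed point $x\in Z$. This group is the reduced cohomology of the link in
degree $i-1$. Since $\Lambda$ is an arbitrary field and the integral homology of
the link is finitely generated, the last assertion follows from the universal
coefficient theorem.
\end{proof}

\subsection{Subvarieties of projective space}

\begin{proof}[Proof of Theorem \ref{thm:Barth}]
Let $Z\subset X=\AAA^{N+1}$ be the cone over $Y$, and let
$U=\PP^N\smallsetminus Y$. The morphism $Z\smallsetminus\{0\}\to Y$ is smooth,
hence it preserves multiplicities and the local complete intersection property.
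The vertex adds at most one term to a chain of specializations, so that
$m(Z)\le m+1$. Theorems \ref{thm:lcd} and \ref{thm:perverse} therefore apply with
the bound
$$q=c+(c-1)(m+1)=(c-1)(m+2)+1.$$

For $i\ge1$ we have
$\bigoplus_{t\in\ZZ}H^i\big(U,\shO_U(t)\big)\simeq H^{i+1}_Z(X,\shO_X)$, which
vanishes for $i\ge q$. Every quasi-coherent sheaf on $U$ is a quotient of a
direct sum of sheaves $\shO_U(t)$, so the last assertion follows by descending
induction on $i$.

Let now $\Lambda$ be any field. As $\RG{Z}\Lambda_X[N+1]\in\pD^{\le q}$, the
stalk of $\RG{Z}\Lambda_X$ at the origin has no cohomology in degrees $>N+1+q$.
Since $Z$ is a cone, this gives
$$H^i(X\smallsetminus Z,\Lambda)=0\quad\text{for}\quad i>N+q.$$
If $t$ is the top degree in which $U$ has nonzero cohomology, the Gysin sequence
of the $\CC^*$-bundle $X\smallsetminus Z\to U$ shows that
$H^{t+1}(X\smallsetminus Z,\Lambda)$ surjects onto $H^t(U,\Lambda)$. Hence
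$t\le N+q-1$, and by Poincar\'e duality
$$H^i(\PP^N,Y;\Lambda)\simeq H^i_c(U,\Lambda)\simeq H^{2N-i}(U,\Lambda)^\vee=0
\quad\text{for}\quad i\le N-q.$$
As $\Lambda$ is arbitrary, we conclude that $H_i(\PP^N,Y;\ZZ)=0$ for $i\le N-q$,
which is the range in the statement.

Suppose finally that $Y$ is irreducible. The pair $(\PP^N,Y)$ is $1$-connected,
so we may assume that $N-q\ge2$. In this case $N\ge2c+1$, hence $2\dim Y>N$. An
irreducible subvariety of $\PP^N$ satisfying this inequality is simply connected,
whatever its singularities; see \cite[Corollary 5.3]{FL}. The relative Hurewicz
theorem now gives $\pi_i(\PP^N,Y)=0$ for $i\le N-q$.
\end{proof}

\begin{example}[Optimality of the range]\label{ex:Stiefel}
Given $c\ge2$ and $m\ge0$, put $t=m+2$ and $s=t+c-1$. Let $Y\subset\PP^N$, with
$N=st-1$, be the projectivization of the variety in Example \ref{ex:minors}, so
that $m(Y)=m$. The complement of $Y$ is homotopy equivalent to the quotient by
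$S^1$ of the Stiefel manifold of unitary $t$-frames in $\CC^s$. This quotient is
a compact orientable manifold of dimension $2st-t^2-1$. By duality,
$H^i(\PP^N,Y;\QQ)\ne0$ for
$$i=2N-(2st-t^2-1)=t^2-1=N-(c-1)(m+2).$$
\end{example}

Our argument is homological, and the fundamental group enters only through the
result quoted from \cite{FL}. We therefore leave open the following.

\begin{question}
\emph{Is the rectified homotopical depth of $Z$, in the sense of \cite{HaLe},
always at least $n-c-(c-1)\,m(Z)$?}
\end{question}

\section{The Hodge filtration and the Du Bois complex}\label{ch:Hodge}

\subsection{Vanishing of the initial terms of the Hodge filtration}
We use the six functors for algebraic mixed Hodge modules from
\cite[\S4]{Saito-MHM}. For a mixed Hodge module $M$ on a variety $V$, we write
$F_kM=0$ if this vanishing holds for the filtered \emph{right} $\Dmod$-modules
that represent $M$ in local embeddings of $V$ in smooth varieties. The first
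nonzero term of the Hodge filtration is also the first nonzero graded piece of
the de Rham complex. The condition is thus equivalent to
\begin{equation}\label{eq:GrDR}
\Gr^F_p\DR(M)=0\quad\text{for all}\quad p\le k,
\end{equation}
and does not depend on the embeddings.

\begin{definition}
We denote by $\bD^{\le a}_k(V)$ the class of those
$M\in\bD^b\big(\mathrm{MHM}(V)\big)$ such that $F_k\cH^i(M)=0$ for all $i>a$.
\end{definition}

Membership in this class can be checked \'etale locally. By the strictness of
morphisms of mixed Hodge modules, the class is closed under extensions and direct
summands.

\begin{lemma}\label{lem:Hodge}
Let $M\in\bD^b\big(\mathrm{MHM}(V)\big)$.
\begin{enumerate}
\item[i)] If $\rho$ is a finite morphism defined on $V$, then
$M\in\bD^{\le a}_k$ if and only if $\rho_*M\in\bD^{\le a}_k$.
\item[ii)] Let $\iota$ be the inclusion of a closed subset of $V$ that is locally
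defined by $r\ge1$ equations, and $j$ that of its complement. If
$j^*M\in\bD^{\le a}_k$, then $j_*j^*M\in\bD^{\le a+r-1}_k$. If
$M\in\bD^{\le a}_k$, then $\iota^!M\in\bD^{\le a+r}_k$.
\item[iii)] If $M\in\bD^{\le a}_k(V)$, and $P$ is a mixed Hodge module on $W$
with $F_{-1}P=0$, then $M\boxtimes P\in\bD^{\le a}_k(V\times W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\rho_*$ is exact on mixed Hodge modules, commutes with $\Gr^F_p\DR$
by \cite[2.3.7]{Saito-MHP}, and is conservative on complexes of coherent sheaves.
Hence i) follows from (\ref{eq:GrDR}).

For ii), we may work locally and assume that $V$ is smooth. If $r=1$, then $j_*$
is exact, and on the underlying $\Dmod$-modules it is the sheaf-theoretic direct
image. A section of such a direct image is zero as soon as its restriction to the
open subset is zero. Therefore $j_*$ preserves the vanishing of $F_k$. The first
assertion follows for all $r$ by induction, using the Mayer--Vietoris triangle.
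The second one then follows from i) and the triangle
$\iota_*\iota^!M\to M\to j_*j^*M\overset{+1}\to$.

Finally, iii) holds since $\cH^i(M\boxtimes P)=\cH^i(M)\boxtimes P$, and the
$k^{\rm th}$ term of its Hodge filtration is
$\sum_{b\ge0}F_{k-b}\cH^i(M)\boxtimes F_bP$.
\end{proof}

For a variety $V$ with structure map $a_V$, we put $D_V=a_V^!\QQ^H$. We have
$D_X=\QQ^H_X[2n](n)$, where the Tate twist makes the Hodge filtration on
$\omega_X$ jump at $0$. Since $D_Z=\iota^!D_X$ for
$\iota\colon Z\hookrightarrow X$, the $k^{\rm th}$ term of the Hodge filtration
on $\cH^{q-n}(\iota_*D_Z)$ is $\omega_X\otimes F_k\cH^q_Z(\shO_X)$, with the
indexing of \cite{MP}. In other words,
\begin{equation}\label{eq:dictionary}
F_k\cH^q_Z(\shO_X)=0\ \text{ for all }\ q>Q
\quad\Longleftrightarrow\quad D_Z\in\bD^{\le Q-n}_k(Z).
\end{equation}

\subsection{The filtered bound}
To descend along the finite cover while keeping track of the filtration, we use
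the intersection complex of $W$.

\begin{proof}[Proof of Theorem \ref{thm:Hodge}]
Consider the filtration (\ref{eq:filtration}) of $S$. In view of
(\ref{eq:dictionary}), it is enough to show by induction on $i$ that on
$Z\smallsetminus S_i$ we have
$$D_Z\in\bD^{\le a_i}_k,\quad\text{where}\quad a_i=c-n+(c-1)i.$$
For $i=0$ this is the hypothesis. For the induction step, we may assume that we
are in the setting of Proposition \ref{prop:model}. Let $Z'=Z\times_BW$, with
projections $\rho\colon Z'\to Z$ and $g\colon Z'\to W$, and let $\pi_Z$ and
$\pi_W$ be the restrictions of $\pi$. We put
$$P=\mathrm{IC}^H_W(d)\quad\text{and}\quad M=g^!P[d].$$
On the smooth locus of $W$ we have $P[d]=D_W$, so $F_{-1}P$ is supported on the
singular locus. As $P$ has no nonzero $\Dmod$-submodule supported there, it
follows that $F_{-1}P=0$.

\smallskip\noindent
\emph{Step 1.} We show that $D_Z$ is a direct summand of $\rho_*M$. Since $\pi_W$
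is finite, $\pi_{W*}P$ is a polarizable pure Hodge module on $B$. Over a dense
open subset on which $\pi_W$ is \'etale, it has $\QQ^H_B[d](d)$ as a direct
summand, by the trace. By semisimplicity the same holds over all of $B$, that is,
$D_B$ is a direct summand of $\pi_{W*}P[d]$. Base change gives
$$\rho_*M=\rho_*g^!P[d]\simeq\pi_Z^!\pi_{W*}P[d],$$
and this has $\pi_Z^!D_B=D_Z$ as a direct summand.

\smallskip\noindent
\emph{Step 2.} Let $j\colon Z'\smallsetminus\Delta\hookrightarrow Z'$ be the
inclusion. We show that $j^*M\in\bD^{\le a_i}_k$. By factoring $g$ through the
closed embedding $\epsilon\colon Z'\hookrightarrow Z\times W$, we can write
$$M\simeq\epsilon^!\big(D_Z\boxtimes P[d]\big).$$
Over $Z\smallsetminus S_i$, the inductive hypothesis and Lemma
\ref{lem:Hodge}iii) give $D_Z\boxtimes P[d]\in\bD^{\le a_i-d}_k$. The image of
$\epsilon$ is the preimage of the diagonal of $B\times B$, hence it is locally
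defined by $d$ equations. By Lemma \ref{lem:Hodge}ii) (or trivially, if $d=0$),
we have $M\in\bD^{\le a_i}_k$ on $\rho^{-1}(Z\smallsetminus S_i)$. This open set
contains $Z'\smallsetminus\Delta$ by Proposition \ref{prop:model}iii).

\smallskip\noindent
\emph{Step 3.} Let $\sigma\colon W\to Z'$ be the diagonal embedding. It is a
section of $g$, so $\sigma^!M\simeq P[d]$, and we have an exact triangle
$$\sigma_*P[d]\longrightarrow M\longrightarrow j_*j^*M
\overset{+1}\longrightarrow.$$
The first term is concentrated in degree $-d\le c-n\le a_{i+1}$. Since $\Delta$
is locally defined by $c$ equations, Step 2 and Lemma \ref{lem:Hodge}ii) show
that the third term lies in $\bD^{\le a_i+c-1}_k$. Therefore
$M\in\bD^{\le a_{i+1}}_k$. By Lemma \ref{lem:Hodge}i) and Step 1, the same holds
for $D_Z$.
\end{proof}

\subsection{Depth, local vanishing, and $h$-differentials}\label{scn:DB}
For a bounded complex $K$ of coherent sheaves on $X$, we put
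$\depth(K)=n-\max\{i\mid\mathcal{E}xt^i_{\shO_X}(K,\omega_X)\ne0\}$.

\begin{proof}[Proof of Corollary \ref{cor:depth}]
Let $Q=c+(c-1)\,m(Z,S)$, and let $\iota\colon Z\hookrightarrow X$ be the
inclusion. The description of the Du Bois complex in terms of local cohomology in
\cite{MP} gives
$$\derR\mathcal{H}om_{\shO_X}(\DB^p_Z,\omega_X)\simeq
\Gr^F_{p-n}\DR_X\big(\iota_*\iota^!\QQ^H_X[n]\big)[-p].$$
The complex $\Gr^F_{p-n}\DR_X\cH^q_Z(\shO_X)$ lies in nonpositive degrees, and
its terms only involve subquotients of $F_p\cH^q_Z(\shO_X)$. By Theorem
\ref{thm:Hodge}, it vanishes for $p\le k$ and $q>Q$. Hence for $p\le k$ the
right-hand side above has no cohomology in degrees $>Q+p$, so that
$\depth(\DB^p_Z)\ge n-Q-p$.
\end{proof}

We end with two applications. In \cite{MP}, statements of this type are derived
from the bounds of Faltings and Huneke--Lyubeznik, the second one for isolated
singularities.

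\begin{corollary}
Let $f\colon\widetilde X\to X$ be a log resolution of $(X,Z)$ that is an
isomorphism over $X\smallsetminus Z$, and let $E=f^{-1}(Z)_{\rm red}$. Then
$$R^qf_*\Omega^p_{\widetilde X}(\log E)=0\quad\text{for}\quad
p+q\ge n+c+(c-1)\,m(Z).$$
\end{corollary}

\begin{proof}
By \cite[Theorem D]{MP}, the vanishing holds for $p+q\ge n+\lcd(X,Z)$. We
conclude by Theorem \ref{thm:lcd}.
\end{proof}

By \cite[Theorem 7.12]{HJ}, the sheaf of $h$-differentials of degree $p$ on $Z$
is $\cH^0\DB^p_Z$.

\begin{corollary}
Suppose that $Z$ has pure codimension $c$, and let
$j\colon Z_{\rm reg}\hookrightarrow Z$ be the inclusion of the smooth locus. If
$$\codim_Z(Z_{\rm sing})\ge p+2+(c-1)\,m(Z),$$
then $\cH^0\DB^p_Z\simeq j_*\Omega^p_{Z_{\rm reg}}$. In particular, if $Z$ is
also normal, then its $h$-differentials of degree $p$ are the reflexive
differentials.
\end{corollary}

\begin{proof}
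Let $T=Z_{\rm sing}$, which we may assume to be nonempty, and let
$b=\depth(\DB^p_Z)$. By Corollary \ref{cor:depth} and the hypothesis, we have
$b\ge\dim T+2$. Locally on $X$, the complex $\DB^p_Z$ is represented by a bounded
complex of free $\shO_X$-modules placed in degrees $\ge b-n$. Since
$\cH^i_T(\shO_X)=0$ for $i<n-\dim T$, it follows that $\cH^i_T(\DB^p_Z)=0$ for
$i<b-\dim T$, and in particular for $i\le1$. Therefore the morphism
$\DB^p_Z\to\derR j_*\Omega^p_{Z_{\rm reg}}$ is an isomorphism on $\cH^0$.
\end{proof}

\end{document}
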